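# Derivatives of Eisenstein series and $p$-adic Faltings heights

Claude

*Autonomous unpublished manuscript*

Kudla, Rapoport and Yang [21] proved that the heights of the Heegner cycles on a Shimura curve over $\mathbb Q$ are, up to an undetermined constant term, the Fourier coefficients of the derivative of an Eisenstein series of weight $\frac32$. The holomorphic form that they deform also lies in a $p$-adic family of varying weight, for each prime $p$ dividing the discriminant. We show that the derivative of this second family is again a generating series for the heights of the same cycles. The logarithm is replaced by the $p$-adic logarithm, and the complex half plane by Drinfeld's. We prove both identities over totally real fields, with their constant terms.

Here is the precise statement. Let $F$ be a totally real field of degree $d$, with ring of integers $O$ and discriminant $d_F$. Let $\Sigma$ be a finite set of primes such that $d+|\Sigma|$ is odd and at least $3$. Write $\mathfrak D$ for their product, $D=N\mathfrak D$, and $q_w=Nw$. Let $\mathcal X$ be the canonical model over $O$ of the Shimura curve $X$ of discriminant $\mathfrak D$, and let $\omega$ be its relative dualizing sheaf.

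A rational prime $p$ is *admissible* if $F$ has exactly one prime $\mathfrak p$ above $p$, and $\mathfrak p\in\Sigma$. For $F=\mathbb Q$ this means that $p\mid D$. The prime $2$ is allowed. At the real places and at $\mathfrak p$, the curve is uniformized by a half plane, and we give $dz$ the norm $z-\bar z$, up to a constant at the real places. This defines a real height $h_\infty$ and a $p$-adic height $h_p$. For each of them, the special cycles $\mathcal Z(m)$ on $\mathcal X$ give a generating series
$$\phi_{\rm height}=\sum_{m\in O}\langle\hat{\mathcal Z}(m),\hat\omega\rangle\,\mathbf q^m,\qquad \mathbf q^m=e^{2\pi i\,{\rm tr}(m\tau)}.\tag{0.1}$$

For totally positive $m\in O$, let $\chi_m$ and $\mathfrak d_m$ be the character and relative discriminant of $F(\sqrt{-m})$, and write $4mO=\mathfrak d_m\mathfrak f^2$. With $q=q_w$, $n={\rm ord}_w\mathfrak f$ and $\chi=\chi_m(w)$, put
$$b_w(s)=\sum_{i=0}^n q^{i(2s+1)}-\chi q^s\sum_{i=0}^{n-1}q^{i(2s+1)},$$
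$$B_w(s)=\begin{cases}b_w(s)&w\notin\Sigma,\\ (1-q^{s+1})\,b_w(s)+q^{n(2s+1)}(q^{s+1}-\chi)&w\in\Sigma,\end{cases}$$
and
$$a_m(s)=D^{s/2}L(-s,\chi_m)\prod_wB_w(s),\qquad a_0(s)=D^{s/2}\zeta_F(-1-2s)\prod_{w\in\Sigma}(1-q_w^{s+1}).\tag{0.2}$$
For even $\kappa\ge0$, the series $\sum a_m(\kappa)\mathbf q^m$ is an Eisenstein series of parallel weight $\frac32+\kappa$. For $\kappa=0$ it is the generating series for the degrees of the $\mathcal Z(m)$. That member is also the value at $s=0$ of a real analytic family $\mathcal E(\tau,s)$ of weight $\frac32$, defined in section 4. Our $s=0$ is the point $s=\frac12$ of [21].

For admissible $p$, define $a_{m,p}(s)$ by omitting the factors at $\mathfrak p$ in (0.2) and replacing $L$ and $\zeta_F$ by their $p$-adic interpolations $L_p$ and $\zeta_p$ [8]. Put $\mathcal E_p(s)=\sum a_{m,p}(s)\mathbf q^m$. Then $\mathcal E_p(0)=\mathcal E(\tau,0)$.

**Theorem A.** (i) *For every $F$ and $\Sigma$,* $\ \phi_{{\rm height},\infty}(\tau)=\mathcal E'(\tau,0)$.

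(ii) *For every admissible prime $p$,* $\ \phi_{{\rm height},p}=\mathcal E_p'(0)$.

Part (ii) contains $p$-adic versions of the arithmetic volume formula and of the Chowla–Selberg formula.

**Corollary B.** *Let $p$ be admissible. Then*
$$\frac{\langle\hat\omega,\hat\omega\rangle_p}{\deg\omega}=-2\frac{\zeta_p'(-1)}{\zeta_p(-1)}+\sum_{w\in\Sigma}\frac{3q_w-1}{2(q_w-1)}\log_pq_w.\tag{0.3}$$
*Let $\mathcal K/F$ be a CM extension inert at the primes of $\Sigma$, with character $\chi$ and relative discriminant $\mathfrak d_{\mathcal K}$. A point $y$ of $X$ with complex multiplication by $O_{\mathcal K}$ has height*
$$h_p(y)=-\frac{L_p'(0,\chi)}{L_p(0,\chi)}+\frac12\log_p\frac{D}{N\mathfrak d_{\mathcal K}}.\tag{0.4}$$

For $F=\mathbb Q$, the nonconstant terms of (i) are Theorem A of [21]; our metric differs from theirs by a constant. The missing constant was found in [22]. Later work on real heights treats $X_0(N)$ [9], higher dimension [17], [3], [15], and the archimedean terms in general [10]. Over totally real fields, the real analogues of (0.3) and (0.4) are theorems of Yuan [27] and of Yuan and Zhang [28]. We use both, so (i) should be regarded as the completion of their results to an identity of generating series.

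The main new result is (ii). The closest earlier results are Ogus's $p$-adic Chowla–Selberg formula [23], which is a crystalline counterpart of (0.4) for $F=\mathbb Q$, and the work of Giampietro–Darmon [12] and Daas [5] on CM values of $p$-adic theta functions. The coefficients with $\chi_m(\mathfrak p)=1$ are given by the Gross–Stark formula [6], [7].

The proof runs as follows. A Hecke operator turns $\mathcal Z(m)$ into the divisor of a section $\Psi$ of a power of $\omega$. We evaluate $\Psi$ on one auxiliary CM cycle and compare the result with the product of a theta series and an Eisenstein series of weight one. This comparison, including the use of adjunction, follows [14], [28] and [1]. In the $p$-adic case, ordinary projection takes the place of holomorphic projection, as in Perrin-Riou's work [24]. A $p$-adic Jensen formula gives a meaning to the mean value of the logarithm of $\|\Psi\|$, and hence to $\langle\hat\omega,\hat\omega\rangle_p$.

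We expect (ii) to hold whenever all primes above $p$ lie in $\Sigma$, but we have not proved this. With several primes above $p$, our comparison also involves the Shimura curves that are split at some of them, and we do not separate their contributions.

**Contents**

Part I. Arithmetic geometry: 1. The curve and its uniformization; 2. Heights; 3. Special cycles and the generating function.

Part II. Eisenstein series: 4. Eisenstein series of weight $3/2$; 5. The main identities.

Part III. Computations, geometric: 6. Hecke operators; 7. Intersection with a CM cycle.

Part IV. Computations, analytic: 8. The kernel function; 9. The real case; 10. The $p$-adic case.

## Part I. Arithmetic geometry

### 1. The curve and its uniformization

Let $\mathbb B$ be the incoherent quaternion algebra over $\mathbb A_F$ ramified at $\Sigma$ and at all real places. Let $\mathbb V$ be its trace zero part, with the reduced norm $Q$. Let $\Lambda\subset\mathbb V_f$ be the trace zero part of a maximal order. Put $G=SO(\mathbb V_f)$ and $K=SO(\Lambda)$.

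We take $X$ to be the Shimura curve of level $K$. It is connected over $F$. The model $\mathcal X$ is regular and proper, and smooth outside $\Sigma$; see [4], [2], [27]. As in [21], we view it as a stack, and local statements are checked on a cover of neat auxiliary level. All degrees and all counts of points or orbits are scaled so that
$$\deg\omega={\rm vol}:=-a_0(0).$$
With this convention, it makes no difference that $K$ contains the Atkin–Lehner involutions.

For a place $w$, let $V^w$ be the ternary space over $F$ obtained by changing the invariant of $\mathbb B$ at $w$. If $w$ is real or lies in $\Sigma$, then
$$X_w^{\rm an}=SO(V^w)(F)\backslash\,\Omega_w\times G^w/K^w,\qquad\Omega_w=\mathbb P^1\smallsetminus\mathbb P^1(F_w).\tag{1.1}$$
The superscript on $G$ and $K$ omits the component at $w$. For $w\in\Sigma$, this holds over an unramified extension and identifies $\mathcal X$ with a quotient of Drinfeld's formal scheme. It is compatible with Hecke operators and with CM points [2], [29, Ch. 8]. The components of the special fibre correspond to the vertices of the tree of $PGL_2(F_w)$, and $\omega$ has degree $q_w-1$ on each.

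A vector $x=\begin{pmatrix}x_1&x_2\\x_3&-x_1\end{pmatrix}\in V^w_w$ defines the vector field
$$\xi_x=(x_2+2x_1z-x_3z^2)\,\partial_z .$$
Its derivative at either zero is $\pm\sqrt{-4Q(x)}$. Call $z\in\Omega_w$ *quadratic* if $[F_w(z):F_w]=2$, and write $\bar z$ for its conjugate. All CM points are quadratic. For quadratic $z$, put
$$t_x(z)=\frac{\xi_x(z)\,\xi_x(\bar z)}{(z-\bar z)^2}.\tag{1.2}$$
If $x=a+y$, where $\xi_a(z)=0$ and $y$ is orthogonal to the line of such vectors $a$, then $t_x(z)=Q(y)$.

### 2. Heights

Let $\ell$ denote either $\log$ or the logarithm $\log_p$ at an admissible prime, with $\log_pp=0$. For $c\ne0$ in a finite extension $H$ of $F_{\mathfrak p}$, put
$$\ell_{\mathfrak p}(c)=[H:F_{\mathfrak p}]^{-1}\log_pN_{H/\mathbb Q_p}(c).$$
Let $C=\frac12(\log4\pi+\gamma)$, where $\gamma$ is Euler's constant. Define the logarithmic norm of a cotangent vector at a quadratic point $z$ by
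$$\lambda(c\,dz)=\begin{cases}\log|c(z-\bar z)|-C&\text{at a real place,}\\ \ell_{\mathfrak p}\big(c(z-\bar z)\big)&\text{at }\mathfrak p.\end{cases}\tag{2.1}$$
A Möbius transformation over $F_w$ changes $c(z-\bar z)$ by an element of norm one. So $\lambda$ descends to $X$.

Let $y$ be a point defined over a number field $H$, and let $\alpha\ne0$ lie in $\omega_y$. In the $p$-adic case, assume that all conjugates of $y$ are quadratic at $\mathfrak p$. Put
$$h_\ell(y)=\frac1{[H:F]}\Big(\ell(N\,{\rm div}\,\alpha)-\sum_\iota\lambda(\alpha^\iota)\Big).\tag{2.2}$$
Here $\iota$ runs over the embeddings of $H$ in $\mathbb C$, or over its $F$-embeddings in $\bar F_{\mathfrak p}$. The product formula shows that (2.2) is independent of $\alpha$. We extend $h_\ell$ additively to divisors on $\mathcal X$. A vertical component above $w$ contributes the degree of $\omega$ on it times $\ell(q_w)$.

Write $h_\ell(X)=\langle\hat\omega,\hat\omega\rangle_\ell/{\rm vol}$. For a CM extension $\mathcal K$ inert at $\Sigma$, let $H_p$ be the right side of (0.4), and put
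$$H_\infty=-\frac{L'(0,\chi)}{L(0,\chi)}+\frac12\log\frac D{N\mathfrak d_{\mathcal K}}+dC.$$
In our normalization, [27, Thm. 1.1] and [28, Thm. 1.7] state that
$$h_\infty(X)=\frac{a_0'(0)}{a_0(0)}+d(2C-1),\qquad h_\infty(y)=H_\infty\quad\text{if $y$ has CM by }O_{\mathcal K}.\tag{2.3}$$

It remains to define $\langle\hat\omega,\hat\omega\rangle_p$. In the rest of this section, $q=q_{\mathfrak p}$ and $\varpi$ is a uniformizer at $\mathfrak p$. For distinct quadratic points put
$$g(z,z')=\ell_{\mathfrak p}(z-z')-\tfrac12\ell_{\mathfrak p}(z-\bar z)-\tfrac12\ell_{\mathfrak p}(z'-\bar z').$$
This function is symmetric and $PGL_2(F_{\mathfrak p})$-invariant. It is bounded, since all quadratic points lie in one finite extension of $F_{\mathfrak p}$.

A quadratic point reduces to a vertex of the tree or to the midpoint of an edge. A *marked point* is a pair $(z,o)$, where $o$ is that vertex or an endpoint of that edge. A divisor with quadratic support becomes a marked divisor when each point of the second kind is split into two halves. A marked divisor on $X$ is *uniform* if its pullback to (1.1) has the same total weight at every vertex.

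By a section of $\omega^k$, for $k\in\mathbb Q$, we mean a formal root of a nonzero rational section over $F$. It is *balanced* if its divisor on $X$ has quadratic support and is uniform. The weight at each vertex is then $k(q-1)$. The logarithm of its norm for the model metric is a harmonic function on the finite quotient graph. Hence this norm is constant on the vertices of each tree.

For a balanced section $\Psi$ with marked divisor $\sum n_{z',o'}(z',o')$, put
$$J_N(\Psi;z,o)=\lambda(\Psi(z))-\sum_{{\rm dist}(o,o')\le N}n_{z',o'}\,g(z,z').\tag{2.4}$$
For $N\ge1$ the singularities cancel, so this is defined also at zeros and poles of $\Psi$.

**Lemma 2.1.** (i) *For fixed marked points with the same vertex, $J_N(\Psi;z_1,o)-J_N(\Psi;z_2,o)\to0$.*

(ii) *There is a number $M(\Psi)\in\mathbb Q_p$ such that $J_N(\Psi;\mathcal D)\to M(\Psi)\deg\mathcal D$ for every uniform marked divisor $\mathcal D$.*

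*Proof.* (i) Choose the coordinate so that $o$ is the Gauss point. Write $\Psi=f\,(dz)^k$ and $u=f/\prod(z-z')^{n_{z',o'}}$, with the product as in (2.4). Replacing $\Psi$ by a fixed power makes all exponents integral. The total weight in the product is $k((q+1)q^N-2)$. Therefore
$$J_N(\Psi;z,o)=\ell_{\mathfrak p}(u(z))+\tfrac12k(q+1)q^N\ell_{\mathfrak p}(z-\bar z)+\text{const}.$$

The function $u$ has no zero or pole within distance $N$ of $o$. Take an edge leading from distance $j-1$ to distance $j\le N$, not in the direction of $\infty$. The model norm of $\Psi$ is the same at both endpoints, so $|f|$ changes along the edge by the factor $q^k$. The weight of the product beyond the edge is $k(q^{N-j+1}-1)$. So $u$ has winding number $-kq^{N-j+1}$ around the corresponding disc.

The standard factorization of a unit on the complement of these discs gives
$$u=c\,(1+\epsilon)\prod_i(z-c_i)^{-kq^{N-j+1}},$$
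where the $c_i\in F_{\mathfrak p}$ are their centres and $|\epsilon|\le|\varpi|^{j-1}$ within distance $\frac12$ of $o$. Taking $j=\lfloor N/2\rfloor$ proves (i).

(ii) The difference $J_{N-1}(\Psi;\mathcal D)-J_N(\Psi;\mathcal D)$ is a weighted sum of $g(z,z')$ over orbits of pairs with ${\rm dist}(o,o')=N$. Put $j=\lfloor N/3\rfloor$. Group the pairs according to the segment left after deleting $j$ edges from each end of the path from $o$ to $o'$.

Each group is a product of two sets, each of total weight $q^j$ times a constant. Within a group, the cross ratio of $z_1,z_2,z_1',z_2'$ is $1+O(\varpi^{j})$. So $g(z,z')$ is a bounded function of $z$, plus a bounded function of $z'$, plus $O(\varpi^j)$. All weights have bounded denominators. Hence each group contributes $O(\varpi^j)$, and so does their sum. This proves convergence. By (i), the limit depends only on $\deg\mathcal D$. ∎

Thus $M(\Psi)$ is the constant in a Jensen formula, and it plays the role of the mean value of $\lambda(\Psi)$. For balanced $\Psi$ we define
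$$k\,\langle\hat\omega,\hat\omega\rangle_p=h_p({\rm div}_{\mathcal X}\Psi)-{\rm vol}\cdot M(\Psi).\tag{2.5}$$

To check that this is consistent, let $\Psi'$ be a balanced section of $\omega^{k'}$, with $k'\neq0$, whose divisor on $X$ is disjoint from that of $\Psi$. Such sections exist by Lemma 6.1. The symmetry of $g$ shows that
$$\lambda(\Psi)({\rm div}\,\Psi')-k'\,{\rm vol}\,M(\Psi)$$
is symmetric in $\Psi$ and $\Psi'$. Compute $h_p({\rm div}_{\mathcal X}\Psi)$ using $\Psi'$. The finite intersection numbers are symmetric, so $k'$ times the right side of (2.5) is symmetric too. Hence (2.5) holds with one number $\langle\hat\omega,\hat\omega\rangle_p$ for all balanced $\Psi$.

### 3. Special cycles and the generating function

Let $m\in O$ be nonzero, and let $\mathfrak a$ be an integral ideal prime to $\mathfrak D$. In the sums below, on $\Omega_w\times\{h\}$, the vector $x$ runs over the $x\in V^w$ with $Q(x)=m$ and $h^{-1}x\in\mathfrak a^{-1}\Lambda^w$.

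If $m$ is totally positive, $Z(m,\mathfrak a)$ is the divisor on $X$ whose pullback to (1.1) is $\sum_x{\rm div}(\xi_x)$. We extend it to a divisor $\mathcal Z(m,\mathfrak a)$ on $\mathcal X$. Outside $\Sigma$ we take the Zariski closure. At $w\in\Sigma$ we take the sum of the positive parts of the divisors of the $\xi_x$ on Drinfeld's formal scheme. For other $m$ we put $\mathcal Z(m,\mathfrak a)=0$. We omit $\mathfrak a$ when $\mathfrak a=O$.

The binary form $\xi_x$ has discriminant $-4m$. So its order along the component attached to a vertex $o$ is
$${\rm ord}_w\mathfrak f-{\rm dist}(o,\mathcal T_x),\tag{3.1}$$
where $\mathcal T_x$ is the vertex, edge or apartment consisting of the lattices stable under the maximal order of $F_w[x]$. For $F=\mathbb Q$, these divisors are therefore those of [21]; see [20] and [21, §11].

At a real place $\sigma$, Kudla's Green function is
$$\Xi_\sigma=-\sum_x{\rm Ei}\big(4\pi v_\sigma t_x(z)\big),\qquad v={\rm Im}\,\tau.$$
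We put
$$\langle\hat{\mathcal Z}(m,\mathfrak a),\hat\omega\rangle_\infty=h_\infty(\mathcal Z(m,\mathfrak a))+\frac12\sum_\sigma\int_{X_\sigma}\Xi_\sigma\,c_1(\hat\omega),\tag{3.2}$$
$$\langle\hat{\mathcal Z}(0),\hat\omega\rangle_\infty=-\langle\hat\omega,\hat\omega\rangle_\infty-\tfrac12{\rm vol}\cdot\log Nv .$$

In the $p$-adic case we put $\langle\hat{\mathcal Z}(0),\hat\omega\rangle_p=-\langle\hat\omega,\hat\omega\rangle_p$ and
$$\langle\hat{\mathcal Z}(m,\mathfrak a),\hat\omega\rangle_p=h_p(\mathcal Z(m,\mathfrak a))+\tfrac12\deg Z(m,\mathfrak a)\,\log_pN(4m)+\sum_x\ell_{\mathfrak p}(u_x).\tag{3.3}$$
The last sum is over the orbits of those $x$ in (1.1) at $\mathfrak p$ for which $\mathcal T_x$ is an apartment. It is empty unless $m$ is totally positive and $\chi_m(\mathfrak p)=1$. On a neat cover, the stabilizer of such an $x$ is generated by a hyperbolic element, and $u_x$ is its multiplier, normalized by ${\rm ord}_{\mathfrak p}u_x>0$. This sum is the counterpart of the regulators in the negative coefficients of [21].

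The middle term of (3.3) is a Green function term. If $\xi_x$ has quadratic zeros $z'$ and $\bar z'$, then
$$g(z,z')+g(z,\bar z')=\tfrac12\ell_{\mathfrak p}\big(t_x(z)/4m\big).\tag{3.4}$$
For a balanced combination of cycles, this middle term is therefore ${\rm vol}$ times the mean value of $-\frac12\sum_x\ell_{\mathfrak p}(t_x)$, in the sense of Lemma 2.1.

These definitions give the two series (0.1).

## Part II. Eisenstein series

### 4. Eisenstein series of weight 3/2

Let $r$ be the Weil representation of the metaplectic cover of $SL_2(\mathbb A_F)$. Let $\varphi$ be the product of the Gaussian and the characteristic function of $\Lambda$.

Let $\mathbb H_w=O_w^2$ with the form $c_wxy$, where $c_w$ generates $\mathfrak D_w$. Put $f_w(g)=r(g)1_{\mathbb H_w}(0)$, which is positive. At a real place put $f_\sigma(g)=|j(g,i)|^{-1}$. With $f$ the product of these functions, let
$$\Phi(g,s)=r(g)\varphi(0)\,f(g)^s,\qquad E(g,s)=\sum_{\delta\in B(F)\backslash SL_2(F)}\Phi(\delta g,s).$$
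In classical coordinates, define
$$\mathcal E(\tau,s)=a_0(s)\Big(\frac{(4\pi)^s}{\Gamma(s+2)}\Big)^dE(\tau,s).\tag{4.1}$$
By (2.3), the normalizing factor has value $-{\rm vol}$ and logarithmic derivative $h_\infty(X)$ at $s=0$. The scaling of $\mathbb H_w$ takes the place of the modification made in [21, (6.29)].

For even $\kappa\ge2$, take $s=\kappa$ and replace $f_\sigma$ by $j(g,i)^{-1}$. This gives a holomorphic Eisenstein series $E_\kappa$ of weight $\frac32+\kappa$.

Let $a$ be a finite idele generating an ideal $\mathfrak a$. Let $[a]$ be the lift of ${\rm diag}(a,a^{-1})$ that acts on Schwartz functions by $\varphi(x)\mapsto|a|^{3/2}\varphi(ax)$. For an automorphic function $R$ of weight $k$, let $c_R(m,\mathfrak a)\mathbf q^m$ be the $m$th Fourier term of $|a|^{-3/2}(Nv)^{-k/2}R(g_\tau[a])$.

Put $\rho_k(t)=(2\pi)^kt^{k-1}/\Gamma(k)$ for $t>0$, and $\rho_k(t)=0$ otherwise. Up to its Weil index, the archimedean Whittaker function of weight $k$ is [21, (15.7)]
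$$W_k(t,v,s)=\frac{(2\pi v)^{s/2}}{\Gamma(s/2)}\int_0^\infty e^{-4\pi vy}\,y^{s/2-1}\rho_{k+s/2}(t+y)\,dy.\tag{4.2}$$
In the holomorphic family it is replaced by $(-1)^{\kappa/2}\rho_{k+\kappa}(t)$.

**Proposition 4.1.** (i) *Let $m$ be totally positive, and let $a_{m,\mathfrak a}$ be defined as $a_m$, with $\mathfrak f$ replaced by $\mathfrak{fa}$. Then*
$$c_{E_\kappa}(m,\mathfrak a)=N\mathfrak a^{-\kappa}\,a_{m,\mathfrak a}(\kappa)/a_0(\kappa).$$
*The same formula with $\kappa=0$ holds for $E(g,0)$.*

(ii) *The constant term of $E(g,s)$ is $\Phi(g,s)+O(s^2)$. If $-m$ is a nonzero square, the $m$th coefficient is $O(s^2)$.*

(iii) *For totally positive $m$, as all $v_\sigma\to\infty$, the coefficient of $\mathbf q^m$ in $\mathcal E'(\tau,0)$ tends to*
$$a_m'(0)+a_m(0)\big(dC-\tfrac12\log N(4m)\big).$$

*Proof.* The product of the Weil indices is $-1$, by incoherence. Computing the self-dual volumes gives
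$$c_{E(s)}(m,O)=-2^{-d/2}(d_FD)^{-1-s}\prod_\sigma W_{3/2}(m_\sigma,v_\sigma,s)\prod_w\alpha_w,\tag{4.3}$$
where $\alpha_w$ is the density of the representations of $m$ by $\Lambda_w\oplus\mathbb H_w^s$.

Put $Y=q_w^{-s-1}$, and let $N_j$ be the number of roots of $a^2+m$ modulo $w^j$. The series $\mathsf Z(Y,\chi)=\sum N_jY^j$ is $1-Y^2$ times the zeta function of the order $O_w[\sqrt{-m}]$. The well-known formula for that zeta function (cf. [18]) reads
$$\mathsf Z(Y,\chi)=\frac{1+Y}{1-\chi Y}\Big(\sum_{i\le n}(qY^2)^i-\chi Y\sum_{i<n}(qY^2)^i\Big).$$
The expression in parentheses is $q^{-n(2s+1)}b_w(s)$.

If $w\notin\Sigma$, then $\Lambda_w=\langle-1\rangle\oplus\mathbb H_w$, and $\alpha_w=(1-Y)\mathsf Z(Y,\chi)$. If $w\in\Sigma$, then $\Lambda_w$ is the sum of $\langle-\Delta\rangle$ and $c_w$ times the norm form of the unramified extension $F_w(\sqrt\Delta)$, with $\Delta$ a unit. In that case
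$$\alpha_w=(1+Y)\,Y^{-1}\big(1-\mathsf Z(-Y,-\chi)\big).$$

So $\prod\alpha_w$ is $L(s+1,\chi_m)/\zeta_F(2s+2)$ times a finite product. For totally positive $m$, the functional equations turn (4.3) into
$$c_{E(s)}(m,O)=\frac{a_m(s)}{a_0(s)}\prod_\sigma\frac{\cos\pi s}{\cos(\pi s/2)}\,\frac{W_{3/2}(m_\sigma,v_\sigma,s)}{\rho_{3/2+s}(m_\sigma)}.$$
This gives (i) for $\mathfrak a=O$. Translation by $[a]$ scales the lattices by $\mathfrak a^{-1}$ and contributes the factor $N\mathfrak a^{-s}$, which gives (i) in general. As $v\to\infty$, the function $W_k(t,v,s)$ tends to $2^{-s/2}\rho_{k+s/2}(t)$, together with its derivative in $s$. This gives (iii).

For (ii), the global intertwining operator has at most a simple pole at $s=0$, coming from $\zeta_F$. At each of the $d+|\Sigma|\ge3$ places where $\mathbb V$ is anisotropic, the local operator kills $\Phi(\cdot,0)$. When $-m$ is a square, (4.3) likewise has one pole and $d+|\Sigma|$ zeros. ∎

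### 5. The main identities

The geometric Siegel–Weil formula ([19]; [21, Prop. 7.1] for $F=\mathbb Q$) states that
$$\deg Z(m,\mathfrak a)=-{\rm vol}\cdot c_{E(0)}(m,\mathfrak a)=a_{m,\mathfrak a}(0).\tag{5.1}$$
Theorem A is the corresponding statement for the next Taylor coefficient, in each of the two families.

**Theorem 5.1.** *For all $m$, the coefficient of $\mathbf q^m$ in $\mathcal E'(\tau,0)$ is $\langle\hat{\mathcal Z}(m),\hat\omega\rangle_\infty$.*

The integrals in (3.2) tend to $0$ as $v\to\infty$. So, for totally positive $m$, Theorem 5.1 and Proposition 4.1(iii) give
$$h_\infty(\mathcal Z(m))=a_m'(0)+a_m(0)\big(dC-\tfrac12\log N(4m)\big).\tag{5.2}$$

**Theorem 5.2.** *Let $p$ be admissible. If $m$ is zero or totally positive, then $\langle\hat{\mathcal Z}(m),\hat\omega\rangle_p=a_{m,p}'(0)$.*

The remaining coefficients in Theorem A(ii) vanish on both sides. Theorem 5.1 is proved in section 9, and Theorem 5.2 in section 10.

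## Part III. Computations: geometric

### 6. Hecke operators

Fix $m\ne0$ in $O$ such that $-m$ is not a square. Choose a finite set $\mathcal L$ of primes not dividing $2md_F\mathfrak D$. We require that $\mathcal L$ generate the narrow class group and contain a prime with $\chi_m(\mathfrak l)=-1$.

Let $\mathcal S$ be the $\mathbb Q$-vector space with basis the symbols $[\mathfrak a]$, where $\mathfrak a$ runs over the integral ideals supported in $\mathcal L$. Every quantity attached to $(m,\mathfrak a)$ is extended linearly to $\phi\in\mathcal S$. Put $k(\phi)=\deg Z(\phi)/{\rm vol}$. For $\mathfrak l\in\mathcal L$ put
$$T_{\mathfrak l}[\mathfrak a]=[\mathfrak{al}]+\begin{cases}\chi_m(\mathfrak l)\,[\mathfrak a]&\mathfrak l\nmid\mathfrak a,\\ q_{\mathfrak l}\,[\mathfrak a/\mathfrak l]&\mathfrak l\mid\mathfrak a.\end{cases}\tag{6.1}$$

Counting the neighbours of $\Lambda_{\mathfrak l}$ that contain a given vector shows that (6.1) describes the action of the Hecke correspondence on $\mathcal Z(\phi)$ and $\Xi_\sigma(\phi)$. It is also the formula for the metaplectic Hecke operator on the coefficients $c_R(\phi)$ [25].

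Let $\mathfrak m$ be the ideal generated by the $T_{\mathfrak l}-q_{\mathfrak l}-1$, and put
$$T=\frac12+\frac1{2|\mathcal L|}\sum_{\mathfrak l}\frac{T_{\mathfrak l}}{q_{\mathfrak l}+1}.$$
On functions on $X_\sigma(\mathbb C)$, or on the vertices of (1.1), $T$ is self-adjoint and $0\le T\le1$. By strong approximation and the choice of $\mathcal L$, it fixes only the constants. It has no fixed vector in ${\rm Pic}^0(X)_{\mathbb Q}$.

**Lemma 6.1.** *There is a polynomial $A_0\in\mathbb Q[X]$ with $A_0(1)=1$ and the following properties.*

(i) *If $\phi\in A_0(T)\mathcal S$, then $\mathcal Z(\phi)$ is the divisor on $\mathcal X$ of a section $\Psi_\phi$ of $\omega^{k(\phi)}$. In the $p$-adic case, $\Psi_\phi$ is balanced.*

(ii) *If $\phi\in A_0(T)^2\mathcal S$, then $J_N(\Psi_\phi;\mathcal D)\to M(\Psi_\phi)\deg\mathcal D$ for every divisor $\mathcal D$ over $F$ with quadratic support.*

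*Proof.* Choose $A_0$ so that $A_0(T)$ kills ${\rm Pic}^0(X)_{\mathbb Q}$ and, at each $w\in\Sigma$, projects functions on the vertices onto the constants. The divisor $Z(\phi)$ has the same degree on all geometric components of $X$. So for $\phi\in A_0(T)\mathcal S$ it is the divisor of a section $\Psi$, and it is uniform.

The vertical divisor ${\rm div}_{\mathcal X}\Psi-\mathcal Z(\phi)$ has degree zero on every component of every fibre. It is therefore a combination of fibres over the field of constants of $X$. The class group of that field is finite, so rescaling $\Psi$ removes it. This proves (i).

For (ii), write $\phi=A_0(T)\phi'$ with $\phi'\in A_0(T)\mathcal S$. Up to a constant, which affects both sides equally, $\Psi_\phi=A_0(T)\Psi_{\phi'}$. The correspondences are self-adjoint and preserve $\lambda$, $g$ and the trees. Hence
$$J_N(\Psi_\phi;\mathcal D)=J_N(\Psi_{\phi'};A_0(T)\mathcal D).$$
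The divisor $A_0(T)\mathcal D$ is uniform, so the limit is $M(\Psi_{\phi'})\deg\mathcal D$. Taking $\mathcal D$ uniform shows that $M(\Psi_{\phi'})=M(\Psi_\phi)$. ∎

In the real case, put $e(\phi,s)=c_{E(s)}(\phi)$. In the $p$-adic case, assume that $\chi_m(\mathfrak p)\ne1$, and put $e([\mathfrak a],s)=N\mathfrak a^{-s}a_{m,\mathfrak a,p}(s)/a_{0,p}(s)$. In both cases $e(\phi,0)=-k(\phi)$. Define
$$\Delta_\ell(\phi)={\rm vol}^{-1}\langle\hat{\mathcal Z}(\phi),\hat\omega\rangle_\ell-k(\phi)\,h_\ell(X)+e'(\phi,0).\tag{6.2}$$
Our aim is to show that $\Delta_\ell=0$.

**Lemma 6.2.** *$\Delta_\ell$ vanishes on $\mathfrak m^2\mathcal S$.*

*Proof.* The functional $e(\cdot,s)$ is an eigenvector of $T_{\mathfrak l}$ with eigenvalue $q_{\mathfrak l}^{-s}+q_{\mathfrak l}^{1+s}$. The degree and the integral of $\Xi_\sigma$ are eigenvectors with eigenvalue $q_{\mathfrak l}+1$.

The correspondence $T_{\mathfrak l}$ is finite and flat over $\mathcal X$, and étale outside $\mathfrak l$ [4]. It preserves $\lambda$, and the fibre at $\mathfrak l$ is smooth. So $T_{\mathfrak l}\hat\omega$ differs from $(q_{\mathfrak l}+1)\hat\omega$ by a combination of fibres over the field of constants.

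It follows that $\Delta_\ell((T_{\mathfrak l}-q_{\mathfrak l}-1)\phi)$ is a constant multiple of $k(\phi)$. The functional $k$ vanishes on $\mathfrak m\mathcal S$. ∎

**Lemma 6.3.** *Let $y$ be a point with CM by $F(\sqrt{-m})$. There is an $\varrho\in\mathbb Q^\times_{>0}\otimes\mathbb Q$ such that, for every $\ell$,*
$$h_\ell(\mathcal Z(m))-\deg Z(m)\,h_\ell(y)=\ell(\varrho).$$

*Proof.* Every point of $Z(m)$ is a Hecke translate of a conjugate of $y$. Translation identifies the fibres of $\omega$ and preserves $\lambda$. So only the first term of (2.2) changes. That change and the vertical components are both of the form $\ell(\varrho)$, with $\varrho$ independent of $\ell$. ∎

### 7. Intersection with a CM cycle

Fix a CM extension $\mathcal K/F$ that is inert at $\Sigma$ and unramified above $2$. Let $\chi$ be its character. Let $\delta_w$ be its ramification index at a finite place $w$, and put $\delta_\sigma=1$. Embed $\hat O_{\mathcal K}$ in the maximal order of $\mathbb B$, and let $P$ be the resulting CM cycle over $F$. The value of a function at $P$ means its average over the geometric points of $P$.

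We have $\mathbb V=\mathcal K^0(\mathbb A)\oplus\mathbb W$, where $\mathcal K^0$ is the trace zero line and $\mathbb W$ is an incoherent plane. For $t\in F^\times$, let $\varepsilon_w(t)=1$ if $\mathbb W_w$ represents $t$, and $\varepsilon_w(t)=-1$ otherwise. The set ${\rm Diff}(t)$ of places with $\varepsilon_w=-1$ has odd cardinality.

The lattice $\Lambda_w\cap\mathbb W_w$ is $O_{\mathcal K,w}$, with its norm form multiplied by a generator of $\mathfrak D_w$. If $\delta_w=1$, it is an orthogonal summand of $\Lambda_w$. If $\delta_w=2$, then $w$ is odd, and $\Lambda_w$ is glued from it and from $O^0_{\mathcal K,w}$ along their discriminant groups of order $q_w$.

For $a\in\mathcal K^0$, put $t=m-Q(a)$. If $t\neq0$, put $e={\rm ord}_w(t\mathfrak a^2/\mathfrak D)$ and
$$\beta_w(s)=\begin{cases}\sum_{j=0}^e(\chi(w)q_w^{-s})^j&\delta_w=1,\ e\ge0,\\ 1+\varepsilon_wq_w^{-(e+1)s}&\delta_w=2,\ e\ge0,\\ 1&\delta_w=2,\ e=-1,\\0&\text{otherwise.}\end{cases}$$
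Then $\beta_w(s)/L_w(s+1,\chi)$ is the density of the representations of $t$ by
$$\{y\in\mathbb W_w:\ a+y\in\mathfrak a^{-1}\Lambda_w\}\oplus\mathfrak a^{-1}\mathbb H_w^s,$$
where the ideal $\mathfrak D\mathfrak a^{-2}$ of values is given volume $1$. The first two cases are the usual Gauss sum computation. In the third case, $Q$ is equidistributed on a coset of that ideal.

Put $\nu_w=\frac12\max(0,e+1)$. The formulas show that
$$q_w^{\,s\,{\rm ord}_w(t\mathfrak a^2\mathfrak d_{\mathcal K}/\mathfrak D)}\beta_w(s)=\varepsilon_w\beta_w(-s),\qquad \beta_w'(0)=\delta_w\nu_w\log q_w\ \text{ if }\varepsilon_w=-1.\tag{7.1}$$

Suppose that ${\rm Diff}(t)=\{w\}$. Consider the vectors $a+y\in V^w$ of norm $m$ that satisfy the lattice condition away from $w$. Their number, averaged over $P$, is
$$r_w(t)=\frac{2^{d-1}\delta_w}{L(0,\chi)}\prod_{w'\ne w}\beta_{w'}(0).\tag{7.2}$$
To see this, unfold the average over the norm one torus of $\mathcal K$, giving its maximal compact subgroup volume $1$. The local integrals are $\beta_{w'}(0)/\delta_{w'}$. By the class number formula, the total mass is $2^{1-d}L(0,\chi)/\prod\delta_{w'}$.

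Let $\mu(\mathfrak a)$ be the number of $a\in\mathcal K^0$ with $Q(a)=m$. This is the multiplicity of $P$ in $Z(m,\mathfrak a)$. Put
$$i_\ell(\mathfrak a)=\mu(\mathfrak a)\,\ell(N\mathfrak a)+\sum_{w<\infty}\ \sum_{a:\ {\rm Diff}(t)=\{w\}}\nu_w\,r_w(t)\,\ell(q_w).$$
For $\phi\in A_0(T)\mathcal S$, write $k=k(\phi)$ and $\mu=\mu(\phi)$. Let $\Psi^\natural\in\omega^{k+\mu}|_P$ be the leading coefficient of $\Psi_\phi$ along $P$, divided by $(-4m)^{\mu/2}$. In (1.1), this is the value at $P$ of $\Psi_\phi$ divided by the factors $\xi_a$ that vanish there.

**Proposition 7.1.** *We have*
$$(k+\mu)\,h_\ell(P)=i_\ell(\phi)-\lambda(\Psi^\natural)(P).$$
*In the real case, the last term is summed over the real places.*

*Proof.* We apply (2.2) to $\Psi^\natural$, so we need its valuation at each finite place $w$.

Let $w\notin\Sigma$. At the reduction of a point of $P$, the completed local ring of $\mathcal X$ is the deformation ring of a one-dimensional divisible $O_w$-module of height $2$ [4]. The divisor $\mathcal Z(m,\mathfrak a)$ is the sum of the loci to which the endomorphisms $\varpi_w^{{\rm ord}_w\mathfrak a}x$ lift; these loci are flat. Here $x$ runs over the vectors of norm $m$ satisfying the lattice condition away from $w$. They lie in $V^w$ if $w$ is nonsplit in $\mathcal K$, and in $\mathcal K^0$ if $w$ is split [29, Ch. 8].

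Write $x=a+y$. If $y\ne0$, Gross's formula for the endomorphisms of canonical liftings [13] gives the intersection multiplicity $\nu_w$, normalized by ${\rm ord}_w$.

If $y=0$, the locus contains the point of $P$. An element $b\in O_{\mathcal K,w}$ acts on the two graded pieces of the Hodge filtration by $b$ and $\bar b$. By Grothendieck–Messing theory, the obstruction to lifting $b$ along a tangent vector is multiplication by $b-\bar b$. So the local equation has derivative $\varpi_w^{{\rm ord}_w\mathfrak a}\sqrt{-4m}$, up to a unit. This term therefore contributes ${\rm ord}_w\mathfrak a$.

Let $w\in\Sigma$. A point $z$ of $P$ reduces to a vertex, and we choose the coordinate so that $z-\bar z$ is a unit. If $\xi_x$ is integral at this vertex, it is the local equation. If it is not, then by (3.1) it has no zero in the residue disc of $z$. By (1.2), a term with $y\ne0$ contributes $\frac12\max(0,{\rm ord}_wt)=\nu_w$. A term with $y=0$ contributes nothing.

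Averaging by (7.2) gives $i_\ell(\phi)$. ∎

## Part IV. Computations: analytic

### 8. The kernel function

With the notation of section 4, put
$$I(g,s)=\sum_{\delta\in B(F)\backslash SL_2(F)}f(\delta g)^s\sum_{a\in\mathcal K^0}r(\delta g)\varphi(a).$$
Let $I_\kappa$ be its holomorphic version, of weight $\frac32+\kappa$. Each is a finite sum of products of a unary theta series and an Eisenstein series attached to $\mathbb W$.

So $c_{I(s)}(m,\mathfrak a)$ is a sum over $a\in\mathcal K^0$. The terms with $t=0$ come from the constant terms of those Eisenstein series. A term with $t\ne0$ equals
$$-\frac{N\mathfrak a^{s}\,(d_FD)^{-s}}{(d_F\,N\mathfrak d_{\mathcal K})^{1/2}\,L(s+1,\chi)}\prod_\sigma W_1(t_\sigma,v_\sigma,s)\prod_w\beta_w(s).\tag{8.1}$$

**Proposition 8.1.** *The function $R=\frac12I'(\cdot,0)-E'(\cdot,0)-H_\infty E(\cdot,0)$ is rapidly decreasing, with all its derivatives. Moreover,*
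$$\tfrac12c_{I'(0)}(\phi)=\mu(\phi)\big(\tfrac12\log Nv+H_\infty\big)-i_\infty(\phi)-\tfrac12\sum_\sigma\Xi^*_\sigma(\phi)(P),$$
*where $\Xi^*_\sigma$ is $\Xi_\sigma$ with the terms singular at $P$ omitted.*

*Proof.* Let $\Gamma_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2)$. Under $s\mapsto-s$, the function $\Gamma_{\mathbb R}(s+2)|t|^{-s/2}W_1(t,v,s)$ is multiplied by ${\rm sgn}(t)$; see [21, (15.6)]. Together with (7.1), this shows that each of the weight one series is $c(s)$ times its value at $-s$. Here
$$c(s)=-(d_FD)^{-s}\frac{L^*(s)}{L^*(s+1)},\qquad L^*(s)=(d_FN\mathfrak d_{\mathcal K})^{s/2}\,\Gamma_{\mathbb R}(s+1)^dL(s,\chi).$$
We have $c(0)=-1$ and $c'(0)=2H_\infty$.

On a Siegel set, $I(g,s)$ therefore differs from $\Phi(g,s)+c(s)\Phi(g,-s)$ by a rapidly decreasing function. Proposition 4.1(ii) now gives the first assertion.

The terms with $t=0$ contribute $\mu(\mathfrak a)(\frac12\log Nv-\log N\mathfrak a+H_\infty)$ to $\frac12c_{I'(0)}(m,\mathfrak a)$. The derivative of (8.1) vanishes unless ${\rm Diff}(t)$ is a single place. For $t>0$ we have $W_1(t,v,0)=2\pi$, and for $t<0$ we have $W_1'(t,v,0)=-\pi\,{\rm Ei}(4\pi vt)$. By (7.1) and (7.2), the derivative is $-2\nu_wr_w\log q_w$ if that place is finite, and $r_\sigma{\rm Ei}(4\pi v_\sigma t_\sigma)$ if it is real. ∎

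Now let $p$ be admissible, and let $\kappa$ run over the integers $2(p-1)p^j$ with $j$ large. The operator $U$ on forms of weight $\frac32+\kappa$ is given by
$$c_{UR}(m,\mathfrak a)=q_{\mathfrak p}^\kappa\,c_R(m,\mathfrak{ap}).$$
Let $\sum^{(N)}$ denote the sum over the $a\in\mathcal K^0$ with ${\rm Diff}(t)=\{\mathfrak p\}$ and ${\rm ord}_{\mathfrak p}t\ge2-2N$. Put
$$S_N=\mu+\sum\nolimits^{(N)}r_{\mathfrak p}(t),\qquad S_N'=\tfrac12\sum\nolimits^{(N)}r_{\mathfrak p}(t)\log_pN(t)-i_p-H_p\,(S_N-\mu).$$
These are functions of $\mathfrak a$, and hence linear functionals on $\mathcal S$.

**Proposition 8.2.** *For fixed $\phi$, and uniformly in $N\ge1$,*
$$c_{U^NI_\kappa}(\phi)=S_N(\phi)+\kappa S_N'(\phi)+O(\kappa^2),\qquad c_{U^NE_\kappa}(\phi)=e(\phi,\kappa)+O(\kappa^2).$$
*The numbers $S_N(\phi)$ and $S_N'(\phi)$ are $p$-adically bounded.*

*Proof.* Apply the functional equation of $L(s,\chi)$ and (7.1) to the holomorphic version of (8.1). This gives
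$$c_{U^NI_\kappa}(m,\mathfrak a)=N\mathfrak a^{-\kappa}\Big(\mu-\frac{2^d}{L(-\kappa,\chi)}\sum_{a:\ t\gg0}\ \prod_w\varepsilon_w\beta_w(-\kappa)\Big),$$
where the $\beta_w$ are formed with the ideal $\mathfrak{ap}^N$.

Modulo $q_{\mathfrak p}^\kappa$, which is $O(\kappa^2)$, the factor $\beta_{\mathfrak p}(-\kappa)$ is $1$ if ${\rm ord}_{\mathfrak p}t\ge1-2N$, and $0$ otherwise. In the same way we may replace $L(-\kappa,\chi)$ by $L_p(-\kappa,\chi)$, and $L_p(0,\chi)=2L(0,\chi)\ne0$. The other factors are integral polynomials in the $q_w^\kappa$. So their Taylor expansions have uniformly bounded coefficients and remainders.

A factor at $w\ne\mathfrak p$ with $\varepsilon_w=-1$ vanishes at $\kappa=0$. Since $|{\rm Diff}(t)|$ is odd, only two kinds of terms survive modulo $\kappa^2$.

If ${\rm Diff}(t)=\{\mathfrak p\}$, then ${\rm ord}_{\mathfrak p}t$ is even. By (7.1) and (7.2), the term in the parenthesis is
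$$r_{\mathfrak p}(t)\Big(1+\kappa\big(\tfrac12\log_pN(t)+\log_pN\mathfrak a-H_p\big)\Big).$$

If ${\rm Diff}(t)=\{w\}$ with $w\ne\mathfrak p$, then ${\rm ord}_{\mathfrak p}t$ is odd. It is positive, because ${\rm ord}_{\mathfrak p}Q(a)$ is even for $a\neq0$ and $m$ is integral. So the term is $-\kappa\,\nu_wr_w\log_pq_w$, independently of $N$.

Adding these terms gives the first formula. The second follows from Proposition 4.1(i), since $B_{\mathfrak p}(\kappa)\equiv1\pmod{q_{\mathfrak p}^\kappa}$ when the exponent $n$ is positive. ∎

### 9. The real case

*Proof of Theorem 5.1.* For $m=0$, the assertion follows from (2.3) and Proposition 4.1(ii). If $-m$ is a square, both sides vanish, since the spaces $V^w$ are anisotropic. In the remaining cases the assertion is that $\Delta_\infty([O])=0$.

For $\phi\in A_0(T)\mathcal S$, the function
$$\Theta_\sigma=\lambda(\Psi_\phi)+\tfrac12\Xi_\sigma(\phi)$$
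is smooth on $X_\sigma(\mathbb C)$. Using $-{\rm Ei}(-y)=-\log y-\gamma+o(1)$ and the value of $C$, we get
$$\Theta_\sigma(P)=\lambda(\Psi^\natural)(P)+\tfrac12\Xi_\sigma^*(P)-\tfrac12\mu\log v_\sigma.$$
Propositions 7.1 and 8.1, together with $h_\infty(P)=H_\infty$, then give
$$c_R(\phi)=-\sum_\sigma\Theta_\sigma(P)-e'(\phi,0).$$
Let $\bar\Theta_\sigma$ be the mean value of $\Theta_\sigma$. Computing $\langle\hat\omega,\hat\omega\rangle_\infty$ with the section $\Psi_\phi$ shows that $\sum\bar\Theta_\sigma$ is the sum of the first two terms of (6.2). Hence
$$\Delta_\infty(\phi)=\sum_\sigma\big(\bar\Theta_\sigma-\Theta_\sigma(P)\big)-c_R(\phi).\tag{9.1}$$

Replace $\phi$ by $T^N\phi$, and let $N\to\infty$. The functions $T^N\Theta_\sigma$ are equicontinuous and converge to $\bar\Theta_\sigma$ in $L^2$, so they converge uniformly. The first term of (9.1) therefore tends to $0$.

For the second term we use the classification of the unramified genuine unitary representations at $\mathfrak l$ [11]. The eigenvalues of $T_{\mathfrak l}$ lie in $[-q_{\mathfrak l}-1,q_{\mathfrak l}+1]$. The value $q_{\mathfrak l}+1$ occurs only for the even Weil representation of the form $-x^2$. That representation has no $m$th Whittaker functional if $\chi_m(\mathfrak l)=-1$.

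By the spectral theorem, $T^NR$ converges in $L^2$, with all derivatives, to a function on which every $T_{\mathfrak l}$ acts by $q_{\mathfrak l}+1$. By the choice of $\mathcal L$, its $m$th coefficient vanishes. So $\Delta_\infty(T^N\phi)\to0$.

By Lemma 6.2, $\Delta_\infty(T^N\phi)$ is an affine function of $N$. It therefore vanishes identically. Finally, choose a multiple $A$ of $A_0$ with $A\equiv1\pmod{(X-1)^2}$. Then $\Delta_\infty([O])=\Delta_\infty(A(T)[O])=0$. ∎

### 10. The $p$-adic case

The forms $I_\kappa$ and $E_\kappa$ have the same constant term. So $R_\kappa=I_\kappa-E_\kappa$ is a cusp form of weight $\frac32+\kappa$, on a group of type $\Gamma_0(4\mathfrak D)$ that does not depend on $\kappa$.

We use two known results.

* Shimura's lifts [25, §6] embed this space of cusp forms in a sum of copies of the space of Hilbert cusp forms of parallel weight $2+2\kappa$ and fixed level. They carry $U$ to $U_{\mathfrak p}$, and $T_{\mathfrak l}$ to $q_{\mathfrak l}^{-\kappa}$ times the usual Hecke operator.
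* By Hida theory [16], [26], the characteristic polynomial $\Pi(X,\kappa)$ of $T$ on the ordinary part of the latter space has constant degree for $\kappa$ $p$-adically close to $0$, and its coefficients are analytic in $\kappa$. The roots of $\Pi(X,0)$ are eigenvalues on cusp forms of weight $2$.

These roots are algebraic and different from $1$. So we can choose $A\in\mathbb Q[X]$ divisible by $A_0^2\,\Pi(X,0)^2$, with $A\equiv1\pmod{(X-1)^2}$.

**Proposition 10.1.** *Assume that $m$ is totally positive and $\chi_m(\mathfrak p)\ne1$. For $\phi\in A(T)\mathcal S$,*
$$\Delta_p(\phi)=-\big(k(\phi)+\mu(\phi)\big)\big(h_p(P)-H_p\big).$$

*Proof.* For fixed $\kappa$, the operators $U^N$ tend to $0$ on the nonordinary part. On the ordinary part,
$$\Pi(T,0)^2=\big(\Pi(T,0)-\Pi(T,\kappa)\big)^2,$$
which is $\kappa^2$ times a polynomial in $T$ of bounded degree with bounded coefficients. By Proposition 8.2, for each fixed element of $\mathcal S$, the corresponding coefficient of $U^NR_\kappa$ is bounded independently of $N$ and $\kappa$. Therefore
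$$\limsup_{N\to\infty}\big|S_N(\phi)+\kappa S_N'(\phi)+k-\kappa\,e'(\phi,0)\big|_p=O(|\kappa|_p^2).$$
Letting $\kappa\to0$ gives $S_N(\phi)\to-k$. Dividing by $\kappa$ and letting $\kappa\to0$ again gives $S_N'(\phi)\to e'(\phi,0)$.

We now interpret these sums on $\Omega_{\mathfrak p}$. Let $z$ be a point of $P$, reducing to the vertex $o$. The order of $\xi_{a+y}$ at $o$ is $\min({\rm ord}_{\mathfrak p}2a,\frac12{\rm ord}_{\mathfrak p}t)$. So $S_N$ counts the vectors $x$ for which this order is at least $1-N$. By (3.1), these are the $x$ with
$${\rm dist}(o,\mathcal T_x)\le N':={\rm ord}_{\mathfrak p}\mathfrak f+N-1.$$
Consider the quantity
$$\lambda(\Psi^\natural)(P)-\tfrac12\sum\nolimits^{(N)}r_{\mathfrak p}(t)\log_pN(t)+\tfrac12S_N\log_pN(4m).\tag{10.1}$$
By (3.4), it equals $J_{N'}(\Psi_\phi;P)$ if $\chi_m(\mathfrak p)=-1$. If $\chi_m(\mathfrak p)=0$, the mean of its values for $N$ and $N-1$ equals $J_{N'}(\Psi_\phi;P)$.

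By Proposition 7.1, (10.1) is also equal to
$$-(k+\mu)h_p(P)-S_N'-H_p(S_N-\mu)+\tfrac12S_N\log_pN(4m).$$
Let $N\to\infty$ and apply Lemma 6.1(ii). This gives
$$M(\Psi_\phi)=-(k+\mu)\big(h_p(P)-H_p\big)-e'(\phi,0)-\tfrac12k\log_pN(4m).$$
On the other hand, $M(\Psi_\phi)=h_p(\mathcal Z(\phi))/{\rm vol}-k\,h_p(X)$ by (2.5). The assertion follows from (3.3) and (6.2). ∎

**Corollary 10.2.** *We have $h_p(P)=H_p$. For every totally positive $m$ with $\chi_m(\mathfrak p)\ne1$,*
$$\langle\hat{\mathcal Z}(m),\hat\omega\rangle_p=a_{m,p}'(0)+a_m(0)\Big(h_p(X)-\frac{a_{0,p}'(0)}{a_{0,p}(0)}\Big).\tag{10.2}$$

*Proof.* Take $m=Q(a)$ for a nonzero $a\in O_{\mathcal K}\cap\mathcal K^0$. Then $\mu([\mathfrak a])=2$ for all $\mathfrak a$. By (6.1), the functional $\mu\circ\prod_{\mathfrak l}(T_{\mathfrak l}-q_{\mathfrak l}-1)$ is a nonzero multiple of the coefficient of $[O]$.

This functional stays nonzero after composition with any nonzero polynomial in the $T_{\mathfrak l}$. To see this, evaluate the composite on the symbol $[\mathfrak a]$ whose exponents are those of a monomial of top degree. So there is a $\phi\in A(T)\mathfrak m^2\mathcal S$ with $\mu(\phi)\ne0$. For this $\phi$ we have $k(\phi)=0$, and $\Delta_p(\phi)=0$ by Lemma 6.2. Proposition 10.1 gives $h_p(P)=H_p$.

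For general $m$, the same proposition now gives $\Delta_p([O])=\Delta_p(A(T)[O])=0$. This is (10.2). ∎

*Proof of Theorem 5.2 and Corollary B.* Let $y$ have CM by the maximal order of a field inert at $\Sigma$. Choose $m$ so that this field is $F(\sqrt{-m})$, and form $H_\infty$ and $H_p$ for it. By (2.3) and (5.2), the element $\varrho$ of Lemma 6.3 satisfies
$$\log\varrho=a_m(0)\Big(\sum_w\frac{B_w'(0)}{B_w(0)}-\log N\mathfrak f\Big).$$
The right side is a rational combination of logarithms of primes, so it determines $\varrho$. The same formula therefore holds with $\log_p$, and the term at $\mathfrak p$ then vanishes. Lemma 6.3 gives
$$\langle\hat{\mathcal Z}(m),\hat\omega\rangle_p=a_{m,p}'(0)+a_m(0)\big(h_p(y)-H_p\big).\tag{10.3}$$

First take $y$ in $P$. Comparing (10.2) with (10.3) gives $h_p(X)=a_{0,p}'(0)/a_{0,p}(0)$. This is (0.3), and it is Theorem 5.2 for $m=0$. Then (10.2) is Theorem 5.2 for $\chi_m(\mathfrak p)\ne1$, and (10.3) for general $y$ gives (0.4).

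It remains to treat totally positive $m$ with $\chi_m(\mathfrak p)=1$. In this case $\mathcal Z(m)$ is supported in the fibre at $\mathfrak p$, so only the last sum in (3.3) survives. Put $\mathsf L=\sum_x{\rm ord}_{\mathfrak p}u_x$. This number does not change when $m$ is replaced by $p^2m$. To compute it, we may therefore assume that $n={\rm ord}_{\mathfrak p}\mathfrak f\ge1$.

Write $q=q_{\mathfrak p}$. By (3.1), each vertex of an apartment $\mathcal T_x$, together with the branches leaving it, contributes
$$(q-1)\Big(n+\sum_{j=1}^n(q-1)q^{j-1}(n-j)\Big)=q^n-1$$
to the degree of $\omega$ on $\mathcal Z(m)$. Hence $h_\infty(\mathcal Z(m))=(q^n-1)\,\mathsf L\log q$. On the other hand, $B_{\mathfrak p}(0)=0$ and $B_{\mathfrak p}'(0)=(q^n-1)\log q$. So (5.2) gives
$$\mathsf L=L(0,\chi_m)\prod_{w\ne\mathfrak p}B_w(0).$$

Each $u_x$ is a $\mathfrak p$-unit of norm one in $F(\sqrt{-m})$, of nonzero valuation. For such a unit, the Gross–Stark formula [6], [7] states that
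$$L_p'(0,\chi_m)=-\frac{\ell_{\mathfrak p}(u_x)}{{\rm ord}_{\mathfrak p}u_x}\,L(0,\chi_m).$$
Therefore
$$\sum_x\ell_{\mathfrak p}(u_x)=-L_p'(0,\chi_m)\prod_{w\ne\mathfrak p}B_w(0)=a_{m,p}'(0).\qquad∎$$
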